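# Deleting an eigenvalue: instance optimality of Krylov solvers against randomized and quantum algorithms

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that on every Hermitian spectrum, no adaptive randomized algorithm solves linear systems to high accuracy with fewer than about half the matrix–vector products used by the standard Krylov solver. This holds even if the algorithm knows all the eigenvalues. It extends the deterministic theorem of Nemirovsky, Yudin and Chou to randomized algorithms, and it bounds what a probabilistic linear solver can learn under any unitarily invariant prior. A second theorem compares arbitrary algorithms with conjugate gradients on an individual real system. We also determine the worst-case complexity of positive definite systems in every dimension: it is $\Theta(\min\{n,\sqrt\kappa\log(1/\varepsilon)\})$ for both randomized and quantum queries.

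The proofs rest on one exact identity. If an eigenvalue $y$ is deleted from a randomly rotated Hermitian matrix, the acceptance probability of a $T$-query classical algorithm is a polynomial in $y$ of degree at most $2T$.

## 1. Introduction

Hennig [1] interprets the conjugate gradient method (CG) as Bayesian inference. He asks how much information $T<n$ products with $A$ provide about the solution of $Ax=b$, and how large an error bar they leave. In Gaussian models the answer depends on the prior and on the search directions [1, 2]. We address the underlying model-free question:

> On the matrix at hand, can any other search directions or inference rule extract substantially more from $T$ products than a Krylov solver does?

We work in exact arithmetic. For an invertible Hermitian matrix $A$, put
$$\rho_k(A)=\min_{\deg p\le k,\ p(0)=1}\ \max_{\lambda\in\operatorname{spec}A}|p(\lambda)|.$$
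With $k$ products, MINRES attains relative residual at most $\rho_k(A)$. If $A$ is positive definite, CG attains relative energy-norm error at most $\rho_k(A)$.

### 1.1 Previous results

**Deterministic algorithms.** Traub and Woźniakowski [3] asked whether Krylov information is optimal on rotation-invariant classes of matrices. Nemirovsky and Yudin [4], Chou [5] and Nemirovsky [6] showed that for symmetric matrices it is, up to a factor of about two. Their adversary chooses the matrix in response to the queries, so the argument does not cover randomized algorithms or average-case error.

**Randomized algorithms.** Known lower bounds use specially constructed spectra.

- Braverman, Hazan, Simchowitz and Woodworth [7] use Wishart matrices. They obtain $\Omega(n)$ at polynomial accuracy and condition number, and $\Omega(\sqrt\kappa/\operatorname{polylog}\kappa)$.
- Dereziński, Epperly and Meyer [9] prove $\Omega(\sqrt\kappa\log(1/\varepsilon))$ for positive definite systems and $\Omega(\kappa\log(1/\varepsilon))$ for general ones, in sufficiently large dimension.
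- Shamir [10] gives a direct proof in dimension of order $T^2$, with every eigenvalue repeated at least $CT$ times. In that dimension his argument also yields the sharp leading constants.
- Chen, Epperly, Mahoney, Meyer and Urschel [11] prove a polynomial-degree lower bound for the class of all normal matrices with eigenvalues in a given set.

The last three works follow Chewi et al. [8] in comparing the algorithm with a block Krylov space of width $T$ and depth $T$. For a simple spectrum, that space is everything once $T^2\ge n$.

**Quantum algorithms.** Childs [12] and Augustino et al. [13] prove lower bounds for products queried in superposition. The latter obtain $\Omega(\min\{n,\sqrt\kappa\})$ at constant accuracy. They note that a joint bound $\Omega(\sqrt\kappa\log(1/\varepsilon))$ does not follow from the known results.

### 1.2 New results

The *cost* of an algorithm is its number of classical queries plus twice its number of quantum queries (Section 2). All other computation is free. Since the solution of a single system can be hard-wired, we present each matrix in a uniformly random orthonormal basis.

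**Theorem 1 (every spectrum).** Let $m\ge2$. Let $A_0$ be either an invertible complex Hermitian $m\times m$ matrix, or an invertible real symmetric $2m\times2m$ matrix whose eigenvalues have even multiplicity. Let $A=QA_0Q^*$, with $Q$ Haar unitary or Haar orthogonal respectively, and let $b$ be a fixed unit vector. The output $\hat x$ of any algorithm of cost $T$, which may know $A_0$, satisfies
$$\Pr\big(\|b-A\hat x\|\le\varepsilon\big)\cdot\rho_{2T+2}(A_0)\le(m-1)\,\varepsilon^2 .$$

The square on $\varepsilon$ offsets the doubled degree. When $\rho_k$ decays geometrically, no classical algorithm improves on the Krylov rate.

**Corollary 2 (every invariant class).** Let $\mathcal F$ be any set of invertible Hermitian $n\times n$ matrices closed under unitary conjugation, for instance a single orbit, and let $0<\varepsilon\le1/2$. Let $k$ be the least integer with $\rho_k(A)\le\varepsilon$ on $\mathcal F$. Let $c$ be the least cost of attaining relative residual $\varepsilon$ with probability $2/3$ for all $A\in\mathcal F$ and all $b$. If $k\varepsilon\le2/3$, then
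$$k/2-1\le c\le k .$$
In general, $c\le k\le 6j(c+1)+2$, where $j=O(1+\log k/\log(1/\varepsilon))$ is the least positive integer with $k\varepsilon^{2j-1}\le2/3$. The same holds for orthogonally invariant classes of real symmetric matrices with no simple eigenvalues.

**Corollary 3 (every invariant prior).** Draw $A$ from any unitarily invariant distribution on invertible Hermitian $n\times n$ matrices. Fix a unit vector $b$ and $0<\eta<1$. For every algorithm of cost $T$, with probability at least $1-\eta$,
$$\|b-A\hat x\|^2\ge(\eta/n)\,\rho_{2T+2}(A).$$

On this event, either the residual exceeds $\eta/n$, or $2T+2$ steps of MINRES do at least as well. This applies in particular to Bayes-optimal search directions followed by exact posterior inference. It also follows that a residual error bar with coverage $1-\alpha$ must be at least $\sqrt{\eta\rho_{2T+2}(A)/n}$ with probability at least $1-\alpha-\eta$.

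The next theorem treats a given right-hand side, at any accuracy. Let $A_0$ be real, symmetric and invertible. Measure error either by $\|b-A\hat x\|$ or, if $A_0$ is positive definite, by $\|\hat x-A^{-1}b\|_A$. Let $e_k$ be the error after $k$ steps of MINRES or CG respectively on $(A_0,b_0)$, started at zero.

A *padding* replaces $(A_0,b_0)$ by $(A_0\oplus D,\,b_0\oplus0)$, where $D$ is diagonal with entries in $\operatorname{spec}A_0$. It changes neither the set of eigenvalues nor any $e_k$.

**Theorem 4 (every right-hand side).** Rotate the matrix and the right-hand side by the same Haar orthogonal matrix.

(a) If all eigenvalues of $A_0$ have multiplicity at least three, then without padding every algorithm of cost $T$ satisfies
$$\Pr(\mathrm{error}\le\delta)\cdot e_{2T+3}\le\sqrt{4T+5}\;\delta .$$

(b) For arbitrary $A_0$, $b_0$ and $T$, there is a random padding of dimension $O((T+1)\log(T+2))$ on which every algorithm of cost $T$ satisfies
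$$\Pr(\mathrm{error}\le\delta)\cdot e_{2T+3}\le\gamma_T\,\delta,$$
where $\gamma_T\le3$ and $\gamma_T\to1$ as $T\to\infty$.

Finally, put $\theta(\kappa)=\log\frac{\sqrt\kappa+1}{\sqrt\kappa-1}$. For $\kappa\ge2$ we have $2/\sqrt\kappa\le\theta(\kappa)\le\min\{2,3/\sqrt\kappa\}$.

**Theorem 5 (every dimension).** Let $n\ge1$, $\kappa\ge2$ and $0<\varepsilon\le1/7$. The least cost of solving real $n\times n$ systems to relative residual $\varepsilon$ with probability $2/3$ is

(a) $\Theta(\min\{n,\sqrt\kappa\log(1/\varepsilon)\})$ for symmetric matrices with spectrum in $[1,\kappa]$;

(b) $\Theta(\min\{n,\kappa\log(1/\varepsilon)\})$ for matrices with singular values in $[1,\kappa]$, when products with $A^\top$ are also allowed.

As $\varepsilon\to0$, these costs are asymptotic to $\log(1/\varepsilon)/\theta(\kappa)$ and $2\log(1/\varepsilon)/\theta(\kappa^2)$, uniformly in $\kappa$, provided $n$ is at least five times the respective quantity.

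(c) For $\varepsilon\le10^{-4}$, the $\Theta$-bound in (a) also holds for minimizing $f(x)=\frac12x^\top Ax-b^\top x$ to accuracy $f(\hat x)-\min f\le\varepsilon^2(f(0)-\min f)$.

Part (c) gives the joint quantum lower bound missing in [13].

### 1.3 Origin of the tools

The invisible measures of Section 2 are a form of the dual witnesses and Fourier-rank arguments of [12, 13], which descend from the polynomial method [14]. Section 3 uses the classical Gaussian determinant integral. Its simplest special case is the knot-insertion identity for B-splines, through the known link between splines and randomly rotated matrices [15]. Lemma 8 is a standard maximum-volume argument [16]. The deletion lemma for adaptive algorithms (Lemma 7) and its applications are, to our knowledge, new.

## 2. Algorithms and invisible measures

Let $\mathbb F\in\{\mathbb R,\mathbb C\}$. All maps are Borel. An algorithm holds a *record* $s$, initially its input vector. It performs a fixed finite sequence of steps, each of which appends something to the record.

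1. A **free step** appends a random variable whose law depends only on $s$.
2. A **classical query**, of cost 1, appends $Av(s)$ for a vector $v(s)$.
3. A **quantum subroutine** with $t$ oracle calls, of cost $2t$, appends a measurement outcome. Its initial state, gates and measurement depend only on $s$.

Each quantum oracle call has the form
$$\sum_l\Pi_l\otimes U_l(s,Av_l),$$
where the $v_l$ are finitely many fixed vectors, the $\Pi_l$ are orthogonal projections summing to the identity, and the $U_l$ are unitary. We also allow limits of such oracles that converge strongly for each $(A,s)$.

This includes inverse and controlled calls, value and gradient oracles for quadratics at any precision, and the continuous phase oracle $e^{iu^\top Av}$. The output is a classical function of the final record. An algorithm designed under a promise is extended to all Hermitian inputs by stopping it when its budget runs out.

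Call a finite signed measure $\nu$ on pairs $(A,s)$ **$R$-invisible** if
$$\int\varphi(s,AV)\,d\nu=0$$
for every fixed $V\in\mathbb F^{n\times R}$ and every bounded $\varphi$. This says that an image measure vanishes, so it suffices to check continuous $\varphi$.

**Lemma 6.** If $\nu$ is $R$-invisible and $F$ is the bounded output of an algorithm of cost at most $R$, then $\int\mathbb E[F\mid A,s]\,d\nu=0$.

*Proof.* Each step transports $\nu$ to a measure on pairs with a longer record. We show that a step of cost $c\le R$ leaves an $(R-c)$-invisible measure. The lemma then follows by induction. For a free step, the claim follows by averaging $\varphi$ over the new variable.

For a classical query, take a bounded continuous $\varphi$ and a matrix $V$ with $R-1$ columns. If $v(s)$ takes finitely many values, then
$$\int\varphi(s,Av(s),AV)\,d\nu=\sum_u\int\mathbf 1\{v(s)=u\}\,\varphi(s,Au,AV)\,d\nu=0 .$$
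Every Borel $v$ is a pointwise limit of such maps, and dominated convergence applies.

For a quantum subroutine, expand each oracle call in both the bra and the ket. The probability that the outcome lies in a set $B$ becomes a finite sum of bounded functions, each depending only on $s$ and on $A$ applied to $2t$ fixed vectors. For limit oracles, it is a bounded pointwise limit of such sums. Hence
$$\int\Pr(B\mid A,s)\,\varphi(s,AV)\,d\nu=0$$
whenever $V$ has $R-2t$ columns. Product sets determine a measure, so the claim follows. ∎

## 3. The deletion lemma

A **cell** with value $y\in\mathbb R$ is the $1\times1$ matrix $y$ if $\mathbb F=\mathbb C$, and the matrix $yI_2$ if $\mathbb F=\mathbb R$. For a finite list $Y=(y_j)$, let $D(Y)$ be the direct sum of the corresponding cells.

Fix a real diagonal matrix $A_0=\operatorname{diag}(\lambda_1,\dots,\lambda_{n_0})$ and a vector $b_0\in\mathbb R^{n_0}$. We allow $n_0=0$. The random instance $I(Y)$ is
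$$A=Q\,(A_0\oplus D(Y))\,Q^*,\qquad s=Q\,(b_0\oplus0),$$
with $Q$ Haar distributed.

Write $\mathbb E_j$ for expectation on the instance obtained by deleting the $j$th entry of $Y$. All these instances have the same dimension $n$. Write $[x]_0$ for the first $n_0$ coordinates of $x$.

**Lemma 7 (deletion).** Consider an algorithm of cost at most $R$, where $R\ge1$.

(a) If its output $F$ is a bounded real number, there is a real polynomial $a$ of degree at most $2R$ such that
$$\mathbb E_jF=a(y_j)\quad\text{for all }j.$$

(b) Let $\mathbb F=\mathbb R$, and let the output be a bounded vector $f\in\mathbb R^n$. Suppose that real functions $L_j$ on $\operatorname{spec}A_0$ satisfy $\sum_jL_j(\lambda)p(y_j)=p(\lambda)$ whenever $\deg p\le2R$. Then
$$\sum_jL_j(A_0)\,\mathbb E_j[Q^\top f]_0=q(A_0)\,b_0$$
for a polynomial $q$ of degree at most $2R$.

*Proof.* **Step 1: Gaussian probes.** Write one of the instances as $A=Q\Lambda Q^*$ and $s=Q\beta$, with $\Lambda=\operatorname{diag}(t_1,\dots,t_n)$. Draw $V\in\mathbb F^{n\times R}$ independently of $Q$, with density proportional to $e^{-\|V\|_F^2}$. Then $G=Q^*V$ has the same law as $V$ and is independent of $Q$. Moreover,
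$$[s,V,AV]=QZ,\qquad Z=[\beta,G,\Lambda G].$$
The Gram matrix of $Z$ is $\Gamma=Z^*Z=\sum_iz_iz_i^*$, where
$$z_i=\beta_iu+J(t_i)g_i,\qquad u=\begin{pmatrix}1\\0\\0\end{pmatrix}\in\mathbb R^{2R+1},\qquad J(t)=\begin{pmatrix}0\\I_R\\tI_R\end{pmatrix},$$
and the $g_i\in\mathbb F^R$ are independent Gaussian vectors.

For $\Theta\succeq0$ and real $t$, put
$$\Phi(t)=I_R+J(t)^*\Theta J(t),\qquad N(t)=\det\Phi(t)\ge1 .$$
The polynomial $N$ has degree at most $2R$.

The expectation of $e^{-\operatorname{tr}\Theta\Gamma}$ factors over the coordinates. A coordinate with $\beta_i=0$ contributes $N(t_i)^{-1}$ over $\mathbb C$ and $N(t_i)^{-1/2}$ over $\mathbb R$. In both cases a cell with value $y$ contributes $1/N(y)$. Deleting a cell therefore multiplies the product by $N(y)$:
$$\mathbb E_j\,e^{-\operatorname{tr}\Theta\Gamma}=C(\Theta)\,N(y_j),\tag{1}$$
where $C(\Theta)$ does not depend on $j$.

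In the real case, completing the square in $g_i$ for $i\le n_0$ gives
$$\mathbb E_j\big[z_i\,e^{-\operatorname{tr}\Theta\Gamma}\big]=C(\Theta)\,N(y_j)\,\beta_i\,\mu(\lambda_i),\qquad \mu=u-J\Phi^{-1}J^\top\Theta u.\tag{2}$$
The vector $N\mu=Nu-J(\operatorname{adj}\Phi)J^\top\Theta u$ is a polynomial in $t$ of degree at most $2R$.

**Step 2: cancellation.** For (a), take any real numbers $\omega_j$ with $\sum_j\omega_jp(y_j)=0$ whenever $\deg p\le2R$. By (1) and uniqueness of Laplace transforms on the positive semidefinite cone,
$$\sum_j\omega_j\,\mathbb E_jh(\Gamma)=0\quad\text{for all bounded }h.\tag{3}$$

For (b), take any $\xi\in\mathbb R^{n_0}$ orthogonal to all vectors $p(A_0)b_0$ with $\deg p\le2R$. Put $w_j=L_j(A_0)\xi\oplus0$, so that $Z^\top w_j=\sum_{i\le n_0}\xi_iL_j(\lambda_i)z_i$. By (2),
$$\sum_j\mathbb E_j\big[Z^\top w_j\,e^{-\operatorname{tr}\Theta\Gamma}\big]=C(\Theta)\sum_{i\le n_0}\xi_i\beta_i\,N(\lambda_i)\mu(\lambda_i)=0 .$$
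Uniqueness of Laplace transforms, applied to each component, gives
$$\sum_j\mathbb E_j\langle Zh(\Gamma),w_j\rangle=0\quad\text{for all bounded vector-valued }h.\tag{4}$$

**Step 3: restoring the rotation.** Two matrices of the same size with the same Gram matrix differ by a left unitary factor, which is orthogonal over $\mathbb R$. So for bounded $\varphi$, the average $\mathbb E_Q\varphi(QZ)$ is a function of $\Gamma$. This function is the same for every $j$. By (3),
$$\sum_j\omega_j\,\mathbb E_j\varphi(s,V,AV)=0.\tag{5}$$

For bounded $\mathbb R^n$-valued $\varphi$, put $\bar\varphi(Z)=\mathbb E_Q[Q^\top\varphi(QZ)]$. Then $\bar\varphi(OZ)=O\bar\varphi(Z)$ for every orthogonal $O$. Take $O$ to be the identity on $\operatorname{range}Z$ and minus the identity on its complement. This shows that $\bar\varphi(Z)\in\operatorname{range}Z$.

Consequently $\bar\varphi(Z)=Zh$ with $h=\Gamma^+Z^\top\bar\varphi(Z)$. This $h$ is invariant under $Z\mapsto OZ$, so it is a function of $\Gamma$. Apply (4) to $h\,\mathbf 1\{\|h\|\le H\}$ and let $H\to\infty$. Since $Zh$ is bounded, dominated convergence gives
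$$\sum_j\mathbb E_j\langle\varphi(s,V,AV),Qw_j\rangle=0.\tag{6}$$

**Step 4: invisibility.** Define signed measures on pairs $(A,s)$ by
$$\nu_0(B)=\sum_j\omega_j\,\mathbb E_j\mathbf 1_B(A,s),\qquad \nu_l(B)=\sum_j\mathbb E_j\big[(Qw_j)_l\,\mathbf 1_B(A,s)\big]\quad(1\le l\le n).$$
Let $\nu$ be any of them, and let $\varphi$ be bounded and continuous. The function $V\mapsto\int\varphi(s,AV)\,d\nu$ is continuous. By (5) or (6), its Gaussian integral against every bounded function of $V$ is zero. It therefore vanishes identically, so $\nu$ is $R$-invisible.

**Step 5: duality.** Lemma 6 applied to $\nu_0$ gives $\sum_j\omega_j\mathbb E_jF=0$ for every admissible $\omega$. Hence $(\mathbb E_jF)_j$ is the vector of values of a polynomial of degree at most $2R$. This proves (a).

For (b), apply Lemma 6 to $\nu_l$ and $f_l$, and sum over $l$. The result is
$$\Big\langle\xi,\ \sum_jL_j(A_0)\,\mathbb E_j[Q^\top f]_0\Big\rangle=0$$
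for every admissible $\xi$. This proves (b). ∎

## 4. Every spectrum

**Proof of Theorem 1.** Write $A_0$, up to conjugation, as a direct sum of cells with values $y_1,\dots,y_m$. Apply Lemma 7(a) with $n_0=0$ to the list $(0,y_1,\dots,y_m)$, treating the fixed vector $b$ as part of the algorithm. Take
$$F=\mathbf 1\{\|b-A\hat x\|\le\varepsilon\},$$
which can be computed at cost $T+1$. The lemma gives a polynomial $a$ of degree at most $2T+2$.

Deleting the entry $0$ leaves the original instance. So $a(0)$ is the success probability.

Deleting $y_j$ instead leaves a matrix with a zero cell. Whatever $\hat x$ is, the residual is then at least as long as the projection of $b$ onto that cell. This cell is a uniformly random complex line in $\mathbb C^m$, or a uniformly random plane in $\mathbb R^{2m}$. In both cases the squared length of the projection has law $\mathrm{Beta}(1,m-1)$, whose density is at most $m-1$. Hence
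$$0\le a(y_j)\le(m-1)\varepsilon^2\qquad(1\le j\le m).$$
If $a(0)>0$, the polynomial $a/a(0)$ is admissible in the definition of $\rho_{2T+2}(A_0)$, and the theorem follows. ∎

We will use the following restriction principle. An algorithm for $(A_1\oplus A_2,\ b\oplus0)$ with $A_2$ known gives an algorithm of the same cost for $(A_1,b)$, with no larger residual. It simulates $A_2$ and keeps the first block of the output.

**Proof of Corollary 2.** MINRES gives $c\le k$.

Suppose that cost $T$ suffices for relative residual $\delta$ with probability $2/3$ on $\mathcal F$, and put $d=2T+2$. We claim that
$$\rho_d(A)\le\tfrac32\,d\,\delta^2\qquad\text{for all }A\in\mathcal F.\tag{7}$$
We may assume $\rho_d(A)>0$. The polynomials with $p(0)=1$ and $\deg p\le d$ form an affine space of dimension $d$. By Helly's theorem, some $d+1$ distinct eigenvalues of $A$ already give the value $\rho_d(A)$. Split off one cell for each of them, obtaining $A\cong A_1\oplus A_2$.

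Every matrix $QA_1Q^*\oplus A_2$ lies in $\mathcal F$. Restriction and Theorem 1 give $\frac23\rho_d(A)\le d\delta^2$, which is (7).

If $\frac32k\delta^2\le\varepsilon$, then $d\ge k$, since otherwise (7) would contradict the minimality of $k$. Taking $T=c$ and $\delta=\varepsilon$ proves the first assertion.

For the general assertion, run $3j$ rounds of iterative refinement. In each round, call the solver on the current residual and check its correction with one query. Keep the correction only if it reduces the residual by the factor $\varepsilon$.

The number of successful rounds dominates $\mathrm{Bin}(3j,2/3)$. By Chebyshev's inequality, it is below $j$ with probability at most $(2j/3)/(j+1)^2\le1/6$. So we may take $T=3j(c+1)$ and $\delta=\varepsilon^j$. ∎

**Proof of Corollary 3.** Given its spectrum, $A$ is a Haar conjugate of a fixed matrix. If $\rho_{2T+2}(A)=0$ there is nothing to prove. Otherwise apply Theorem 1 conditionally, with $\varepsilon^2=\eta\rho_{2T+2}(A)/n$. ∎

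## 5. Every right-hand side

**Lemma 8.** Let $\Sigma\subset\mathbb R$ be finite and $d\ge0$. There are $M\le2d+1$ distinct nodes $h_j\in\Sigma$ and functions $L_j$ on $\Sigma$ such that, for every $\lambda\in\Sigma$,
$$\sum_jL_j(\lambda)p(h_j)=p(\lambda)\quad(\deg p\le d),\qquad\sum_jL_j(\lambda)^2\le1 .$$

*Proof.* If $|\Sigma|\le2d+1$, use all points and their indicator functions.

Otherwise let $\phi(\lambda)=(1,\lambda,\dots,\lambda^d)^\top$. Choose $2d+1$ nodes maximizing $\det S$, where $S=\sum_j\phi(h_j)\phi(h_j)^\top$. Put $L_j(\lambda)=\phi(h_j)^\top S^{-1}\phi(\lambda)$. The first identity follows at once, and
$$\tau:=\sum_jL_j(\lambda)^2=\phi(\lambda)^\top S^{-1}\phi(\lambda).$$

If $\lambda$ is a node, then $S\succeq\phi(\lambda)\phi(\lambda)^\top$, so $\tau\le1$.

If it is not, add it as a node. The new matrix $S'$ has determinant $(1+\tau)\det S$. Removing a node $h$ multiplies this determinant by $1-\phi(h)^\top S'^{-1}\phi(h)$. Over the $2d+2$ nodes, these factors sum to $d+1$. Maximality gives $(d+1)(1+\tau)\le2d+2$, so $\tau\le1$. ∎

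**Proof of Theorem 4.** Assume that $A_0$ is diagonal. Let $|r|$ denote $\|r\|$ in the residual case and $(r^\top A_0^{-1}r)^{1/2}$ in the energy case. Then
$$e_k=\min_{\deg p\le k,\ p(0)=1}|p(A_0)b_0| .$$
Apply Lemma 8 to $\operatorname{spec}A_0$ with $d=2T+2$, so that $M\le4T+5$. Since $|\cdot|$ is a diagonally weighted Euclidean norm, Cauchy–Schwarz in each coordinate gives
$$\Big|\sum_jL_j(A_0)w_j\Big|^2\le\sum_j|w_j|^2\qquad\text{for all vectors }w_j.\tag{8}$$

For $\mathbf k\in\mathbb Z_{\ge0}^M$, let $I(\mathbf k)$ be the instance padded with $k_j$ cells of value $h_j$. Let $I^0(\mathbf k)$ be the same instance with one further cell of value $0$. The right-hand side is $b=s$. In any dimension where the algorithm is unspecified, let it output zero.

With one extra query, the algorithm can evaluate
$$\mathcal E=\|b-A\hat x\|^2\qquad\text{or}\qquad\mathcal E=\hat x^\top A\hat x-2b^\top\hat x+b_0^\top A_0^{-1}b_0,$$
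according to the error measure. Put
$$\psi=\mathbf 1\{\mathcal E\le\delta^2,\ \|\hat x\|\le H\}.$$
Our bounds will not depend on $H$, and we let $H\to\infty$ at the end.

On $I(\mathbf k)$, $\mathcal E$ is the squared error. On $I^0(\mathbf k)$, we have $\mathcal E\ge|r_0|^2$, where $r_0=b_0-A_0[Q^\top\hat x]_0$. In the energy case this uses that the added cells are positive semidefinite. Therefore
$$v(\mathbf k):=\mathbb E_{I^0(\mathbf k)}[\psi\,r_0]\qquad\text{satisfies}\qquad|v(\mathbf k)|\le\delta .$$

Suppose all $k_j\ge1$, and consider the list of cells of $I^0(\mathbf k)$. Deleting the zero gives $I(\mathbf k)$. Deleting a copy of $h_j$ gives $I^0(\mathbf k-\mathbf 1_j)$, where $\mathbf 1_j$ is the $j$th unit vector.

Apply Lemma 7 with $R=T+1$, using part (a) for $\psi$ and part (b) for $\psi\hat x$. In (b), give weight $L_j$ to one copy of $h_j$ and weight zero to all other entries. We obtain
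$$\sum_jL_j(A_0)\,v(\mathbf k-\mathbf 1_j)=a(A_0)b_0-A_0\,q(A_0)b_0=p_{\mathbf k}(A_0)b_0,$$
where $\deg p_{\mathbf k}\le2T+3$ and $p_{\mathbf k}(0)=a(0)=\Pr_{I(\mathbf k)}(\psi=1)$. Averaging over any finitely supported law of $\mathbf k$ gives
$$\Pr(\psi=1)\;e_{2T+3}\le\Big|\sum_jL_j(A_0)\,\mathbb E\,v(\mathbf k-\mathbf 1_j)\Big|.\tag{9}$$

*Part (a).* Each eigenspace contains a plane orthogonal to $b_0$. Splitting off one such plane at each node exhibits the given system as the padding with $\mathbf k=(1,\dots,1)$ of a smaller system. The smaller system has the same set of eigenvalues and the same $e_k$. By (8), the right side of (9) is at most $\sqrt M\,\delta$.

*Part (b).* We randomize the multiplicities so that the deleted cell is hard to identify. Let $K=\lceil\log_2(4T+5)\rceil\ge3$ and $k_j=1+B_j$, with independent $B_j\sim\mathrm{Bin}(K,1/2)$. The padding has dimension at most $2(K+1)(4T+5)$.

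Put $\zeta_j=(K-B_j)/(B_j+1)$, the ratio of consecutive binomial probabilities. Shifting the summation index gives
$$\mathbb E\,v(\mathbf k-\mathbf 1_j)=\mathbb E[\zeta_j\,v(\mathbf k)]+w_j,\qquad|w_j|\le2^{-K}\delta,\tag{10}$$
where $w_j$ is the contribution of $B_j=0$. The same shift gives
$$\begin{aligned}\mathbb E\zeta_j^2&=\mathbb E\Big[\mathbf 1\{B_j\ge1\}\Big(\frac{K+1}{B_j}-1\Big)\Big]\\&\le(K+1)\,\mathbb E\Big[\frac1{B_j+1}+\frac3{(B_j+1)(B_j+2)}\Big]-1\\&\le1+\frac{12}{K+2}.\end{aligned}$$
The last step uses the binomial estimates
$$\mathbb E\frac1{B_j+1}\le\frac2{K+1},\qquad\mathbb E\frac1{(B_j+1)(B_j+2)}\le\frac4{(K+1)(K+2)}.$$

The $\zeta_j$ are i.i.d., $\sum_jL_j(\lambda)=1$ and $\sum_jL_j(\lambda)^2\le1$. Hence, for every eigenvalue $\lambda$,
$$\mathbb E\Big(\sum_jL_j(\lambda)\zeta_j\Big)^2\le(\mathbb E\zeta_1)^2+\operatorname{Var}\zeta_1\le1+\frac{12}{K+2}.$$

Insert (10) into (9). Bound the main term by Cauchy–Schwarz in each coordinate, using $\mathbb E|v(\mathbf k)|^2\le\delta^2$, and bound the $w_j$ term by (8). The right side of (9) is then at most $\gamma_T\delta$, where
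$$\gamma_T=\sqrt{1+\frac{12}{K+2}}+2^{-K}\sqrt{4T+5}.$$
This is less than $3$ and tends to $1$. ∎

## 6. Every dimension

**Proof of Theorem 5.** Write $C_k$ for the Chebyshev polynomials and $\theta=\theta(\kappa)$.

*Upper bounds.* These are classical. With $n$ queries one reads the whole matrix. For (a) and (c), MINRES and CG need at most $\lceil\log(2/\varepsilon)/\theta\rceil$ products. For (b), CG on the normal equations needs at most $2\lceil\log(2/\varepsilon)/\theta(\kappa^2)\rceil$.

For the lower bounds, let a solver have cost $T$. We have $T\ge1$, since no output is accurate for both $A=I$ and $A=2I$.

*The hard spectrum.* Let $x(\lambda)=(\kappa+1-2\lambda)/(\kappa-1)$, so that $x(0)=\cosh\theta$. For an integer $d\ge1$, define $\lambda_0,\dots,\lambda_d\in[1,\kappa]$ by $x(\lambda_j)=\cos(j\pi/d)$. By Chebyshev alternation, on these nodes
$$\rho_d=1/\cosh(d\theta).$$

*A filter.* To remove the dimension factor in Theorem 1, we first filter the right-hand side. For $0\le2\ell<d$, put
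$$\Delta(x)=\frac{1+2\sum_{k=1}^{\ell}C_k(x)}{2\ell+1},\qquad q(\lambda)=\frac{\Delta(x(\lambda))}{\Delta(x(0))}.$$
Then $q(0)=1$, $\Delta(x(0))\ge1$, and $|\Delta|\le1$ on $[-1,1]$. By discrete cosine orthogonality, the sum of $\Delta(x(\lambda_j))^2$ with its two end terms halved is $d/(2\ell+1)$. Hence
$$\frac1{d+1}\sum_{j=0}^dq(\lambda_j)^2\le\frac1{d+1}\Big(\frac d{2\ell+1}+1\Big)\le\frac2{2\ell+1}.\tag{11}$$

*Part (a).* Set $d=2(T+\ell+1)$. Let $A$ be a Haar rotation of the direct sum of real cells with values $\lambda_0,\dots,\lambda_d$. If $n\ge2(d+1)$, the solver applies to $A$ by restriction from $A\oplus I$.

For a fixed unit vector $b$, use $\ell$ queries to compute $b'=q(A)b$ and a vector $x_0$ with $b-Ax_0=b'$. Run the solver on $b'$ and add $x_0$ to its output. The total cost is $T+\ell$.

By (11) and Markov's inequality, $\|b'\|^2\le6/(2\ell+1)$ with probability at least $2/3$. So the final squared residual is at most $6\varepsilon^2/(2\ell+1)$ with probability at least $4/9$. Theorem 1 with $m=d+1$ gives
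$$\varepsilon^2\ge\frac{2(2\ell+1)}{27\,d\cosh(d\theta)}\qquad\text{if }n\ge4(T+\ell)+6.\tag{12}$$

Taking $\ell=T$, we find that either $n<8T+6$ or
$$\varepsilon^2\ge\frac1{27\cosh((4T+2)\theta)}.\tag{13}$$
Since $T\ge1$ and $\varepsilon\le1/7$, this proves $T=\Omega(\min\{n,\sqrt\kappa\log(1/\varepsilon)\})$.

For the leading constant, suppose $T\le\log(1/\varepsilon)/\theta$, and take $\ell=\lfloor1/\theta\rfloor$. If $n\ge5\log(1/\varepsilon)/\theta$, the dimension condition in (12) holds for all small $\varepsilon$, uniformly in $\kappa$.

With $u=d\theta$, inequality (12) gives $ue^u\ge2/(27\varepsilon^2)$. Thus $u\ge(2-o(1))\log(1/\varepsilon)$, and
$$T=d/2-\ell-1\ge(u/2-3)/\theta\ge(1-o(1))\log(1/\varepsilon)/\theta .$$

*Part (b).* Construct the nodes and the filter for $[1,\kappa^2]$, with $d=T+2\ell+1$. Use the $2(d+1)$ real cells with values $\pm\sqrt{\lambda_j}$. The matrix is symmetric, so transpose queries add nothing.

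Replacing a polynomial by its even part shows that $\rho_{2d}=1/\cosh(d\theta')$, where $\theta'=\theta(\kappa^2)$. The filter $q(A^2)$ costs $2\ell$ queries. The argument above now gives
$$\varepsilon^2\ge\frac{2(2\ell+1)}{27(2d+1)\cosh(d\theta')}\qquad\text{if }n\ge4(d+1).$$

With $\ell=T$, the right side is $2/(81\cosh((3T+1)\theta'))$. Since $\varepsilon^2\le1/49<2/81$, the $\Omega$-bound follows.

For the leading constant, suppose $T\le2\log(1/\varepsilon)/\theta'$ and take $\ell=\lfloor1/\theta'\rfloor$. The dimension condition again holds for small $\varepsilon$. With $u=d\theta'$ we get $ue^u\ge2/(81\varepsilon^2)$. Hence
$$T\ge(u-4)/\theta'\ge(2-o(1))\log(1/\varepsilon)/\theta'.$$

*Part (c).* The accuracy requirement says that $r=b-A\hat x$ satisfies
$$\|A^{-1/2}r\|\le\varepsilon\|A^{-1/2}b\|\le\varepsilon\|b\|.$$
Restrict to spectra in $[1,\kappa']$, where $\kappa'=\min\{\kappa,(2T+1)^2\}$. Define
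$$p(\lambda)=(-1)^T\,\frac{C_{2T+1}(z)}{(2T+1)z},\qquad z=\sqrt{\lambda/\kappa'}.$$
This is a polynomial in $\lambda$ of degree $T$, with $p(0)=1$ and $\sqrt\lambda\,|p(\lambda)|\le1$ on $[0,\kappa']$.

With $T$ further queries we can correct $\hat x$ so that its residual is $p(A)r$, which has norm at most $\varepsilon\|b\|$. Apply (13) at cost $2T$. Either $n<16T+6$, or
$$\varepsilon^2\ge\frac1{27\cosh((8T+2)\theta(\kappa'))}.$$
In the second case $\kappa'=(2T+1)^2$ is impossible, because it would give $\varepsilon^2\ge1/(27\cosh12)>10^{-8}$. So $\kappa'=\kappa$, and the bound follows as in (a). ∎

## 7. What remains open

Over $\mathbb C$, Theorem 1 places no restriction on the spectrum. Over $\mathbb R$, our results need repeated eigenvalues or a padding. The reason is that a single real eigenvalue contributes $N^{-1/2}$ in Lemma 7, so deleting it does not produce a polynomial. We have not proved the unpadded statement for simple real spectra, nor Theorem 4 for simple spectra without padding.

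We also do not know whether the factor two in Corollary 2, or its logarithmic factor at low accuracy, is necessary.
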